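\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\Oc}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}

\begin{document}

\title[Eigenspaces of $\ell$-torsion in class groups]{On eigenspaces of $\ell$-torsion\\ in class groups of number fields:\\ from the perspective of large degree}
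\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\ell$-torsion conjecture is equivalent to the assertion that $|\Hom_H(\Cl_K,M)|\ll D_K^\ep$ for every Galois number field $K$, with group $H$, and every simple $H$-module $M$. The class number gives the exponent $1/2+\ep$. We prove, unconditionally and for every such field, a bound whose exponent is $O(\sqrt{(\log|M|)/n}+(\log |M|)^2/n)$, where $n=|H|$. Thus the exponent for a single eigenspace tends to zero as the degree grows. It follows that $\Cl_K$ is generated as a Galois module by $15n^{-1/2}\log D_K+O_n(1)$ elements. It also follows that the number of Galois fields of degree $n$ and discriminant at most $X$ is bounded by a power of $X$ with exponent $n^{-4/7+o(1)}$, and $n^{-3/4+o(1)}$ in the solvable case. This passes the barrier at $n^{-1/2}$ identified by Lemke Oliver. The proof combines a second moment estimate with the determinant method in high dimension.
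\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$, with class group $\Cl_K$ and discriminant of absolute value $D_K$. The class number formula describes the order of $\Cl_K$, but says very little about its structure. In particular, for the $\ell$-torsion subgroup it gives only
\begin{equation}\label{trivial}
|\Cl_K[\ell]|\le|\Cl_K|\ll_{n,\ep}D_K^{1/2+\ep}.
\end{equation}
A question of Brumer and Silverman \cite{BS96} has led to the expectation that this is far from the truth.

\begin{conjecture}[$\ell$-torsion Conjecture]\label{conj}
For every prime $\ell$ and every $\ep>0$, all number fields $K$ of degree $n$ satisfy $|\Cl_K[\ell]|\ll_{n,\ell,\ep}D_K^\ep$.
\end{conjecture}

Pierce, Turnage-Butterbaugh and Wood \cite{PTBW21} quantified the relations between this conjecture and conjectures on counting number fields. In field counting the class group enters one Galois module at a time. If $K/\Q$ is Galois with group $H$, then the unramified extensions of $K$ that are Galois over $\Q$, with relative group a given $H$-module $M$, are governed by $\Hom_H(\Cl_K,M)$. Conjecture \ref{conj} is equivalent to the assertion that
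\begin{equation}\label{conjM}
|\Hom_H(\Cl_K,M)|\ll_{n,|M|,\ep}D_K^\ep
\end{equation}
for all Galois $K$ and all simple $M$ (see \S\ref{sec_class}).

Consider, for example, a cyclic field of large prime degree and a nontrivial one-dimensional module $M$. All previous bounds for the left side of (\ref{conjM}) known to us have exponent tending to $1/2$ with the degree, even under the Generalized Riemann Hypothesis (see \S\ref{sec_known}). In this paper we prove a bound whose exponent tends to $0$, provided that $\log|M|=o(\sqrt n)$. We do not prove Conjecture \ref{conj} in any new case, and we do not improve the known bounds for the full group $\Cl_K[\ell]$. Our results fall under three themes.

\subsection{A square-root bound for Galois cohomology (\S\ref{sec_coh})}
For a finite set $S$ of places of $\Q$ containing $\infty$, let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$. Our main result is the following.

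\begin{thm}\label{thm_main}
Let $F\subset\Qb$ be a number field of degree $d$. Let $M$ be a $\Gal(\Qb/\Q)$-module of finite order $m\ge2$, generated as a module by an element fixed by $\Gal(\Qb/F)$. If $S$ contains $\infty$ and the primes dividing $mD_F$, then
\[
|H^1(G_S,M)|\ll_{d,m} m^{|S|}\,D_F^{5(\log_2m)^2/d}\prod_{p^v\|D_F}p^{\sqrt{v\log m}}.
\]
\end{thm}

In the bound coming from the class number of $F$, a prime power $p^v\|D_F$ contributes $p^{v/2}$. The theorem replaces $v/2$ by $\sqrt{v\log m}$, at a cost that is small when $d$ is large.

\subsection{The $\ell$-torsion conjecture, one module at a time (\S\ref{sec_class})}
In a Galois field of degree $n$ every ramified prime has $v\ge n/2$, so the gain is large at all primes at once.

\begin{thm}\label{thm_class}
Let $K/\Q$ be Galois of degree $n$ with group $H$, and let $M$ be an $H$-module of finite order $m\geq 2$ generated by one element (for instance, a simple module). Then
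\[
|\Hom_H(\Cl_K,M)|\ll_{n,m}D_K^{\Delta},\qquad \Delta=\sqrt{\frac{2\log m}{n}}+\frac{6(\log_2m)^2}{n}.
\]
In particular, for a prime $\ell\nmid n$ and a character $\chi:H\to\F_\ell^\times$, the $\chi$-eigenspace of $\Cl_K[\ell]$ satisfies this bound with $m=\ell$.
\end{thm}

If $\ell$ is at most a fixed power of $n$, each eigenspace therefore has order $\ll D_K^{O(\sqrt{(\log n)/n})}$. The theorem also has a consequence for the whole class group.

\begin{cor}\label{cor_gen}
If $K/\Q$ is Galois of degree $n$ with group $H$, then $\Cl_K$ can be generated as a $\Z[H]$-module by at most $15\,n^{-1/2}\log D_K+O_n(1)$ elements.
\end{cor}

\subsection{Counting number fields (\S\ref{sec_count})}
Lemke Oliver \cite{LO24} proved that there are $\ll_nX^{4/\sqrt n}$ Galois fields of degree $n$ with discriminant at most $X$. He observed that an exponent $O(n^{-1/2-\delta})$, for any fixed $\delta>0$, would require a breakthrough on torsion in class groups, already for the groups $\F_p\rtimes\F_p^\times$. Theorem \ref{thm_main} supplies the missing input.

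\begin{thm}\label{thm_count}
There is an absolute constant $C$ with the following property. For a finite group $G$ of order $n\ge2$, put
\[
\varpi=\begin{cases}Cn^{1/4}(\log n)^{1/2}&\text{if $G$ is solvable,}\\ Cn^{3/7}(\log n)^3&\text{otherwise.}\end{cases}
\]
For every integer $N\ge1$, there are $\ll_nN^{\varpi}$ Galois extensions of $\Q$ with group $G$ in which every ramified prime divides $N$. Consequently there are $\ll_nX^{2(\varpi+1)/n}$ Galois extensions $K/\Q$ with group $G$ and $D_K\le X$.
\end{thm}

The non-solvable case uses the classification of finite simple groups.

\subsection{Remaining sections}
In \S\ref{sec_method} we outline the method and its sources. In \S\ref{sec_known} we compare our results with earlier work, and the appendix in \S\ref{sec_app} proves an elementary estimate for exponents of monomials.

\subsection{Notational conventions}
We write $A\ll_aB$ or $A=O_a(B)$ if $|A|\le CB$ with $C$ depending only on $a$. For $\lam\in\Z^d$ we write $|\lam|=\sum|\lam_j|$, and $\lam=\lam^+-\lam^-$ is the decomposition into positive and negative parts. For each place $v$ of $\Q$ we fix an embedding $\Qb\to\Qb_v$ and extend $|\cdot|_v$ to $\Qb_v$. We normalize $\ord_p(p)=1$.

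\section{The method: a second moment and a determinant}\label{sec_method}

This section is an informal guide, and the proofs do not rely on it. Write $D=D_F$. After applying duality, we must count a set $\Cc$ of cohomology classes for a subgroup $\Gamma$ of order $m$ in the $d$-dimensional torus attached to $F$. Each class gives a lattice of covolume $\sqrt D$, and on all of these lattices the $\Gamma$-invariant polynomials take values in one number field.

Take from each lattice the points of size at most $Z$. There are about $|\Cc|Z^d/\sqrt D$ in total. A second moment calculation shows that they occupy a positive proportion of the residue classes modulo $Q$, for $Q^d$ nearly as large as this total. So if $\Cc$ is large, we find many points that are congruent to a large modulus and lie on no hypersurface of small degree. Evaluating the invariant monomials at these points gives a nonzero determinant, to which we apply the product formula.

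For trivial $\Gamma$ the resulting inequality would be essentially sharp. In general only one monomial in $m$ is invariant, but in high dimension this costs little. At the auxiliary modulus we lose a factor $m^{-1/d}$, which is close to $1$. At a prime with $p^v\|D$, the normalized valuation of a random monomial has mean $v/2$ and a sub-Gaussian lower tail. Hence any proportion $1/m$ of the monomials has mean at least $v/2-\sqrt{v\log m}$. This is the source of the square root in Theorem \ref{thm_main}.

The determinant method is due to Bombieri and Pila \cite{BP89}, and in its $p$-adic form to Heath-Brown \cite{HB02}. Concentration of the weights of monomials is familiar from Roth's theorem and from Faltings and W\"ustholz \cite{FW94}. The benefit of interpolating in many variables is familiar from list decoding \cite{PV05}. Describing fields by invariants of short vectors goes back to Ellenberg and Venkatesh \cite{EV06}, and the relation between finite Galois modules and class groups of tori is developed by Tsimerman \cite{Tsi12}.

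\section{A bound for Galois cohomology: proof of Theorem \ref{thm_main}}\label{sec_coh}

Throughout this section we put
\[
D=D_F,\qquad L=(\log_2m)^2,\qquad E=\sum_{p^v\|D}\sqrt{v\log m}\,\log p,\qquad \ep=\frac{L}{6d}.
\]
Implied constants depend at most on $d$ and $m$.

\subsection{Reduction to a torus}
Let $\Sigma$ be the set of embeddings $F\to\Qb$. By hypothesis $M\simeq\Z^\Sigma/\Lambda$ for a Galois-stable lattice $\Lambda$ of index $m$. Identify $F\otimes\Qb$ with $\Qb^\Sigma$. An element $\tau\in\Gal(\Qb/\Q)$ acts by $(\tau x)_{\tau\sigma}=\tau(x_\sigma)$, and the fixed ring is $F$. Put $x^\lam=\prod_\sigma x_\sigma^{\lam_\sigma}$, so that $\tau(x^\lam)=(\tau x)^{\tau\lam}$. The Cartier dual of $M$ is
\[
\Gamma=\{\gamma\in(\Qb^\times)^\Sigma:\gamma^\lam=1\text{ for all }\lam\in\Lambda\}.
\]
In the same way we regard $F_v=F\otimes\Q_v$ as a subring of $\Qb_v^\Sigma$. We write $\|y\|=\max_\sigma|y_\sigma|$ for $y\in F_\infty$, and $\Oh=\Oc_F\otimes\widehat\Z$. An adele $y$ has finite part $y_{\rm f}$, and an idele has norm $|y|=\prod_v\prod_\sigma|y_{v,\sigma}|_v$.

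Let $q\nmid mD$ be a prime, to be chosen in \S\ref{sec_det}, and let $S_0$ consist of $\infty$ and the primes dividing $qmD$. Let $\Cc\subset H^1(\Q,\Gamma)$ be the group of classes that are trivial at the places in $S_0$ and unramified elsewhere.

Put $S'=S\cup\{q\}$. By inflation and Tate's Euler characteristic formula \cite[Thm. I.5.1]{Mil06},
\[
|H^1(G_S,M)|\le|H^1(G_{S'},M)|\le m^2|H^2(G_{S'},M)|.
\]
By Poitou--Tate duality \cite[Thm. I.4.10]{Mil06}, the kernel of $H^2(G_{S'},M)\to\prod_{v\in S'}H^2(\Q_v,M)$ is dual to the kernel of $H^1(G_{S'},\Gamma)\to\prod_{v\in S'}H^1(\Q_v,\Gamma)$, which lies in $\Cc$. Each $H^2(\Q_v,M)$ has order at most $m$. Thus $|H^1(G_S,M)|\le m^{|S|+3}|\Cc|$, and it suffices to prove that for some choice of $q$,
\begin{equation}\label{goal}
|\Cc|\ll e^ED^{5L/d}.
\end{equation}

For each $c\in\Cc$, Hilbert's Theorem 90 provides $t_c\in(\Qb^\times)^\Sigma$ such that $\tau\mapsto\tau t_c/t_c$ is a $\Gamma$-valued cocycle representing $c$. Note that $t_c^m\in F^\times$. We attach to $c$ an idele $b_c$ of $F$. If $v\in S_0$, local triviality lets us choose $b_{c,v}\in F_v^\times\cap\Gamma t_c$. If $p\notin S_0$, inertia at $p$ acts trivially on $\Sigma$ and $\Gamma$, and therefore fixes each coordinate of $t_c$. The valuations $\ord_p t_{c,\sigma}$ are then integers, constant on orbits of the decomposition group, and we put $b_{c,p}=(p^{\ord_pt_{c,\sigma}})_\sigma\in F_p^\times$. The product formula for $t_c^m$ gives $|b_c|=1$.

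For $f\in F$, we attach to $x=t_cf$ the adele $\tilde x=b_cf$. Then
\begin{equation}\label{shadow}
|\tilde x_{v,\sigma}|_v=|x_\sigma|_v\quad\text{for all }v,\sigma,\qquad\qquad \tilde x_v\in\Gamma x\quad\text{for all }v\in S_0.
\end{equation}
The same holds for $\xi=t_c^{-1}f$ and $\tilde\xi=b_c^{-1}f$.

If $b_c$ and $b_{c'}$ define the same ideal class, then for some $f\in F^\times$ the $m$-th power of $ft_c/t_{c'}$ lies in $\Oc_F^\times$. Modulo $\Oc_F^\times$ there are at most $m^{2d}$ such elements, and each determines $c-c'$. Hence
\[
|\Cc|\le m^{2d}|\Cl_F|.
\]
By (\ref{trivial}), this proves (\ref{goal}) if $d<10L$, if $E>\frac12\log D$, or if $D$ is bounded. From now on we assume that
\begin{equation}\label{assume}
d\ge10L,\qquad E\le\tfrac12\log D,\qquad D\text{ is sufficiently large in terms of }d,m.
\end{equation}

\subsection{Lattices and their duals}
Put $s=\lfloor\log_2m\rfloor$ and $\beta=(s+1)\log m$, so that $1\le s\le L$ and $\beta\le1.4L$. Define $\kappa,\rho,B$ by
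\begin{equation}\label{kappa}
(d-\beta)\log\kappa=E+\Big(\frac{\beta}{2d}+2\ep\Big)\log D,\qquad \rho=\kappa D^{-1/(2d)},\qquad B=\kappa D^{1/(2d)}.
\end{equation}
Then $1\le\kappa\le B\le D$ and $B^d=\rho^dD$. Let $Q$ be the least power of $q$ exceeding $2B^{s+1}$, and put
\[
P=Q/q,\qquad Z=Q/\rho .
\]
Thus $1\le P\le2B^{s+1}$ and $Z\ge1$. Choose an idele $\delta$ that generates the different of $F$, with $\delta_v=1$ at $\infty$ and at the primes not dividing $D$. For an idele $g$ of norm $1$ and $c\in\Cc$, define
\begin{align*}
X_c&=\{x\in t_cF:\ y=g\tilde x\text{ satisfies }\|y_\infty\|\le Z,\ y_{\rm f}\in\Oh\},\\
\Xi_c&=\{\xi\in t_c^{-1}F^\times:\ \eta=\delta g^{-1}\tilde\xi\text{ satisfies }\|\eta_\infty\|\le\rho,\ \eta_{\rm f}\in\Oh\}.
\end{align*}
We write $\red x$ and $\red\xi$ for the images of $y_q$ and $\eta_q$ in $\Oc_F/Q\Oc_F$. Since $|\eta|=1/D$, the integral ideal $\af(\xi)$ generated by $\eta_{\rm f}$ has norm
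\begin{equation}\label{norm}
N\af(\xi)=D\prod_\sigma|\eta_{\infty,\sigma}|\le B^d .
\end{equation}
As $Q>B$, it follows that $\red\xi\ne0$ for all $\xi\in\Xi_c$.

\begin{lemma}\label{lem_g}
There is a choice of $g$ for which $\sum_{c\in\Cc}|\Xi_c|\ll|\Cc|\kappa^dD^\ep$.
\end{lemma}

\begin{proof}
We average over $g$ in the compact group of idele classes of norm $1$. Give $\Oh^\times$ measure $1$ and use the usual multiplicative measure at infinity. The group then has volume $\asymp_d|\Cl_F|\,\mathrm{Reg}_F$, which is $\gg D^{1/2-\ep/2}$ by the Brauer--Siegel theorem for fields of fixed degree \cite{Bra47}.

By unfolding, the integral of $|\Xi_c|$ is the volume of the set of ideles $\eta$ of norm $1/D$ with $\|\eta_\infty\|\le\rho$ and $\eta_{\rm f}\in\Oh$. Only ideals of norm at most $B^d$ occur, and each contributes $O((1+\log B)^{d})$. The integral is therefore $\ll B^dD^{\ep/2}=\kappa^dD^{1/2+\ep/2}$. Summing over $c$ proves the lemma.
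\end{proof}

Fix such a $g$. We next show that few dual vectors can have the same reduction.

\begin{lemma}\label{lem_coll}
Let $c\in\Cc$ and $\xi\in\Xi_c$. There are $\ll B^{2s}D^\ep$ pairs $(c',\xi')$ with $c'\in\Cc$, $\xi'\in\Xi_{c'}$ and $\red\xi'=\red\xi$.
\end{lemma}

\begin{proof}
Let $\eta,\eta'$ be the corresponding ideles and put $\theta=\xi'/\xi$. Since $\tau\theta/\theta\in\Gamma$, we have $\tau(\theta^\lam)=\theta^{\tau\lam}$ for $\lam\in\Lambda$. We claim that
\begin{equation}\label{short}
\theta^\lam=1\qquad\text{for all }\lam\in\Lambda\text{ with }|\lam|\le s+1.
\end{equation}
Suppose this fails for $\lam$, and let $R$ be the Galois orbit of $\lam$. Then $\prod_{\mu\in R}(\theta^\mu-1)$ is a nonzero rational number. Put $w_{v,\mu}=\eta_v^{\mu^+}(\eta'_v)^{\mu^-}$. For $v\in S_0$, (\ref{shadow}) gives
\[
w_{v,\mu}(\theta^\mu-1)=(\eta'_v)^{\mu^+}\eta_v^{\mu^-}-\eta_v^{\mu^+}(\eta'_v)^{\mu^-}.
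\]
This has absolute value at most $2\rho^{|\lam|}$ for $v=\infty$, and at most $1/Q$ for $v=q$. At every other prime $p$, both $w_{p,\mu}$ and $w_{p,\mu}\theta^\mu$ are integral by (\ref{shadow}), and hence so is their difference.

The vectors $\sum_{\mu\in R}\mu^\pm$ are Galois-invariant, and thus constant on $\Sigma$. Since $|\eta|=|\eta'|=1/D$, we obtain $\prod_v\prod_\mu|w_{v,\mu}|_v=D^{-|R||\lam|/d}$. The product formula now gives $D^{-|\lam|/d}\le2\rho^{|\lam|}/Q$, that is, $Q\le2B^{|\lam|}$. This contradicts the choice of $Q$ and proves (\ref{short}).

Let $U\subset\Q^\Sigma$ be the orthogonal complement of the vectors $\lam$ in (\ref{short}). It is Galois-stable. Given any $s+1$ standard basis vectors, two distinct subsets of them have the same sum in $M$, because $2^{s+1}>m$. So any $s+1$ coordinates are linearly dependent on $U$, and $\dim U\le s$. If $u\in U$ is nonzero, the supports of its Galois translates cover $\Sigma$, and at most $s$ of these translates span the rest. Therefore $u$ has at least $d/s$ nonzero coordinates.

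Put $\af=\af(\xi)$ and $\af'=\af(\xi')$. By (\ref{short}), for each prime $p$ the vector $(\ord_p\theta_\sigma)_\sigma$ lies in $U$. If $p\nmid D$ and $\af,\af'$ differ above $p$, this vector is nonzero and integral, so $\ord_pN(\af\af')\ge d/s$. By (\ref{norm}), the product $\nu$ of all such primes is at most $B^{2s}$. Given $\nu$, the ideal $\af'$ is determined by its part above $\nu D$. For any $\alpha>0$, the number of choices for that part is at most
\[
B^{d\alpha}\prod_{p\mid\nu D}(1-p^{-\alpha})^{-d},
\]
which is $\ll D^{\ep/2}$ for $\alpha=\ep/(4d)$. So there are $\ll B^{2s}D^{\ep/2}$ possibilities for $\af'$.

Finally, suppose that $(c',\xi')$ and $(c'',\xi'')$ give the same ideal. Then $(\xi''/\xi')^m$ is a unit of $F$. By (\ref{norm}), the coordinates of $\eta'_\infty$ and $\eta''_\infty$ have absolute values in $[\rho B^{-d},\rho]$, so the conjugates of this unit have absolute values in $[B^{-dm},B^{dm}]$. There are $\ll(1+\log B)^d$ such units, since a unit cube in logarithmic space contains the images of $O_d(1)$ units. Given $\xi'$, the unit determines $\xi''$ up to $m^d$ choices, and $\xi''$ determines $c''$.
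\end{proof}

\subsection{The second moment}

\begin{lemma}\label{lem_flat}
There is a constant $c_0>0$, depending only on $d$, such that if
\begin{equation}\label{large}
|\Cc|\ge\kappa^dB^{2s}D^{3\ep},
\end{equation}
then $\red x$ takes at least $c_0Q^d$ values as $x$ ranges over the sets $X_c$.
\end{lemma}

\begin{proof}
For $u\in\Oc_F/Q\Oc_F$, let $r(u)$ count the pairs $(c,x)$ with $x\in X_c$ and $\red x=u$. Use self-dual additive measures, so that $\Oh$ has volume $D^{-1/2}$. Since $|gb_c|=1$, the vectors $y_\infty$ with $y\in gb_cF$ and $y_{\rm f}\in\Oh$ form a lattice of covolume $\sqrt D$. By the counting form of Minkowski's theorem,
\begin{equation}\label{first}
\sum_ur(u)\gg_d|\Cc|Z^dD^{-1/2}.
\end{equation}

Fix a Schwartz function $\phi\ge0$ on $F_\infty$, depending only on the signature, such that $\phi\ge1$ on the unit ball and $\widehat\phi$ is supported in the unit ball. Let $\Phi_u(y)=\phi(y_\infty/Z)\mathbf 1_{u+Q\Oh}(y_{\rm f})$. For an idele $h$ of norm $1$, Poisson summation reads
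\[
\sum_{f\in F}\Phi_u(hf)=\sum_{f\in F}\widehat\Phi_u(h^{-1}f/Q).
\]
Taking $h=gb_c$ and summing over $c$, we find, with a suitable sign convention for the additive character, that
\[
r(u)\le\frac{Z^d}{Q^d\sqrt D}\sum_{c\in\Cc}\ \sum_{\xi\in\Xi_c\cup\{0\}}\widehat\phi(\eta_\infty/\rho)\,e^{2\pi i\,\mathrm{Tr}(u\red\xi)/Q}.
\]
The trace pairing on $\Oc_F/Q\Oc_F$ is perfect, since $q\nmid D$. By Parseval's identity, $\sum_ur(u)^2\ll_dZ^{2d}Q^{-d}D^{-1}W$, where $W$ counts the pairs of terms $(c,\xi),(c',\xi')$ with $\red\xi=\red\xi'$. In such a pair $\xi$ and $\xi'$ are both zero or both nonzero. Lemmas \ref{lem_g} and \ref{lem_coll} give
\[
W\le|\Cc|^2+O(|\Cc|\kappa^dB^{2s}D^{2\ep})\le2|\Cc|^2,
\]
by (\ref{large}) and because $D$ is large. The lemma follows from (\ref{first}) and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The determinant}\label{sec_det}
Let $k$ be a large integer, to be chosen in terms of $d$ and $m$ only. Here $o(1)$ denotes a quantity tending to $0$ as $k\to\infty$, uniformly for given $d,m$. Put
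\[
\Lambda_k=\{\lam\in\Lambda\cap\Z_{\ge0}^\Sigma:|\lam|\le k\},\qquad J=|\Lambda_k|,\qquad V=\frac{Jk}{d+1}.
\]
There are finitely many lattices of index $m$ in $\Z^d$, and counting their points in a simplex gives
\begin{equation}\label{count}
J=(1+o(1))\frac{k^d}{d!\,m},\qquad \sum_{\lam\in\Lambda_k}|\lam|=(d+o(1))V.
\end{equation}
We take $q$ to be the least prime exceeding $k/c_0$ that does not divide $mD$. Then $q\ll_k\log D$.

Suppose that (\ref{large}) holds. We will derive a contradiction. By Lemma \ref{lem_flat}, there is $u_0\in\Oc_F$ such that at least $c_0q^d>kq^{d-1}$ values of $\red x$ are congruent to $u_0$ modulo $P$. For the corresponding points write $y_q=u_0+Pz$, with $z\in\Oc_F\otimes\Z_q\simeq\Z_q^d$.

No nonzero polynomial of degree at most $k$ over $\Qb_q$ vanishes at all these $z$. Indeed, after scaling and reduction it would give a nonzero polynomial of degree at most $k$ with more than $kq^{d-1}$ zeros in $\F_q^d$, contrary to the Schwartz--Zippel lemma. So the monomials $y_q^\lam$ with $\lam\in\Lambda_k$ are linearly independent on our points. By (\ref{shadow}) we have $y_q^\lam=g_q^\lam x^\lam$. We can therefore select $x_1,\dots,x_J$ among these points with
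\[
\Theta=\det(x_i^\lam)_{i\le J,\ \lam\in\Lambda_k}\ne0.
\]

Since $\tau(x_i^\lam)=x_i^{\tau\lam}$, Galois conjugation permutes the columns, and $\Theta^2\in\Q^\times$. Put
\[
\Theta_v=\Theta\prod_{\lam\in\Lambda_k}g_v^\lam=\det\big((g_vx_i)^\lam\big).
\]
The vector $\sum_{\lam\in\Lambda_k}\lam$ is constant on $\Sigma$, and $|g|=1$. Hence
\begin{equation}\label{product}
\sum_v\log|\Theta_v|_v=0.
\end{equation}
Let $y_i=g\tilde x_i$. By (\ref{shadow}), we have $|\Theta_p|_p\le1$ for every prime $p$, and $\Theta_v=\det(y_{i,v}^\lam)$ for $v\in S_0$. We estimate $\Theta_v$ at three kinds of places.

\smallskip
\emph{The infinite place.} Expanding the determinant and using (\ref{count}) gives
\begin{equation}\label{est_inf}
\log|\Theta_\infty|\le\log J!+(d+o(1))V\log Z.
\end{equation}

\emph{The prime $q$.} Each $y^\lam$ is an integral combination of the monomials $(y-u_0)^e$ with $e\in\Z_{\ge0}^\Sigma$ and $|e|\le k$. At each $y_{i,q}$ such a monomial is divisible by $P^{|e|}$. By the Cauchy--Binet formula, $\Theta_q$ is an integral combination of determinants $\det((y_{i,q}-u_0)^e)$, each involving $J$ distinct exponents $e$. Lemma \ref{lem_app}(i) gives
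\begin{equation}\label{est_q}
\log|\Theta_q|_q\le-(dm^{-1/d}-o(1))V\log P.
\end{equation}

\emph{The ramified primes.} Let $p^v\|D$ with $p>d$, and let $A=(\sigma\omega_j)_{\sigma,j}$ for an integral basis $\omega_1,\dots,\omega_d$ of $F$. Over the valuation ring of $\Qb_p$, write
\[
A=A_1\,\mathrm{diag}(\alpha_1,\dots,\alpha_d)\,A_2
\]
with $A_1,A_2$ invertible, and put $a_j=\ord_p\alpha_j\ge0$. Then $\sum a_j=v/2$. The entries of $A^{-1}$ are conjugates of elements of the inverse different. As $p$ is tame, $pA^{-1}$ is integral, so $a_j\le1$ for all $j$.

The vector $z_i=A_1^{-1}y_{i,p}$ has $j$-th coordinate of valuation at least $a_j$. Each $y^\lam$ is an integral combination of monomials $z^e$ in $z=A_1^{-1}y$ with $|e|\le k$. By the Cauchy--Binet formula and Lemma \ref{lem_app}(ii),
\begin{equation}\label{est_p}
\log|\Theta_p|_p\le-\Big(\frac v2-\sqrt{v\log m}-o(1)\Big)V\log p.
\end{equation}

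\subsection{Conclusion of the proof}
The primes $p\le d$ contribute $O_d(1)$ to $\log D$. Inserting (\ref{est_inf})--(\ref{est_p}) into (\ref{product}) and dividing by $V$, we obtain
\[
0\le d\log Z-dm^{-1/d}\log P-\tfrac12\log D+E+o(1)\log(ZPD)+O_k(1).
\]
Now $d\log Z=d\log P+d\log q-d\log\kappa+\frac12\log D$ and $d(1-m^{-1/d})\le\log m$. Also $\log(ZPD)\le\log q+O(\log D)$, with an implied constant independent of $k$. Choosing first $k$ and then $D$ sufficiently large, and using $P\le2B^{s+1}$, we deduce that
\[
d\log\kappa\le\beta\log B+E+\ep\log D.
\]
Since $\log B=\log\kappa+\frac1{2d}\log D$, this contradicts (\ref{kappa}).

Thus (\ref{large}) is false, and $|\Cc|<\kappa^{d+2s}D^{s/d+3\ep}$. By (\ref{assume}),
\[
\frac{d+2s}{d-\beta}\le1+\frac{3.4L}{0.86d}\le1+\frac{4L}d\le1.4.
\]
Using (\ref{kappa}) and $E\le\frac12\log D$, we conclude that
\[
\log|\Cc|\le E+\Big(\frac{2L}d+1.4\Big(\frac{0.7L}d+2\ep\Big)+\frac Ld+3\ep\Big)\log D\le E+\frac{5L}d\log D.
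\]
This proves (\ref{goal}), and with it Theorem \ref{thm_main}. \qed

\section{Relation to the $\ell$-torsion conjecture}\label{sec_class}

\subsection{Context of the formulation by modules}
Let $Y$ be a nonzero finite $\Z[H]$-module. By Nakayama's lemma and Wedderburn's theorem, the least number of generators of $Y$ is
\begin{equation}\label{gen}
\max_{M\text{ simple}}\left\lceil\frac{\log|\Hom_H(Y,M)|}{\log|M|}\right\rceil .
\end{equation}
Indeed, the ratio is the multiplicity of $M$ in the largest semisimple quotient of $Y$, divided by the dimension of $M$ over its endomorphism field. The same description shows that $|\Hom_H(Y,M)|\le|Y|$ for simple $M$.

Taking $Y=\Cl_K/\ell\Cl_K$, we see that Conjecture \ref{conj} implies (\ref{conjM}). Conversely, an $\F_\ell[H]$-module with $j$ generators has order at most $\ell^{nj}$, so (\ref{conjM}) implies the conjecture for Galois fields. The general case follows by passing from a field $F$ to its Galois closure $K$. Here $D_K\le D_F^{O_n(1)}$, and the kernel of $\Cl_F\to\Cl_K$ embeds in the group $H^1(\Gal(K/F),\Oc_K^\times)$, which has order $O_n(1)$.

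\subsection{Proof of Theorem \ref{thm_class}}
Let $S$ consist of $\infty$ and the primes dividing $mD_K$, and let $G_{K,S}$ be the kernel of $G_S\to H$. By class field theory, $\Hom_H(\Cl_K,M)$ embeds in $H^1(G_{K,S},M)^H$. The inflation-restriction sequence then gives
\[
|\Hom_H(\Cl_K,M)|\le|H^1(G_S,M)|\,|H^2(H,M)|\ll_{n,m}|H^1(G_S,M)|.
\]
Apply Theorem \ref{thm_main} with $F=K$. If $p^v\|D_K$ and $p$ has ramification index $e\ge2$, then $v\ge n(1-1/e)\ge n/2$. Hence $\sqrt{v\log m}\le v\sqrt{(2\log m)/n}$. Since $m^{|S|}\ll_{n,m}D_K^{1/n}$, the first assertion follows.

If $\ell\nmid n$, the $\ell$-Sylow subgroup of $\Cl_K$ has a direct summand $Y$ cut out by the Teichm\"uller lift of $\chi$. The eigenspace is $Y[\ell]$, and $|Y[\ell]|=|Y/\ell Y|=|\Hom_H(\Cl_K,\F_\ell(\chi))|$. \qed

\subsection{Proof of Corollary \ref{cor_gen}}
We bound the ratio in (\ref{gen}) for $Y=\Cl_K$ and a simple module $M$ of order $m$. If $\log m\ge\sqrt n$, then (\ref{trivial}) shows that it is at most $n^{-1/2}\log D_K+O_n(1)$. Otherwise $m$ is bounded in terms of $n$, and by Theorem \ref{thm_class} the ratio is at most
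\[
\Big(\sqrt{\frac2{n\log m}}+\frac{6\log m}{n(\log2)^2}\Big)\log D_K+O_n(1)\le\frac{15}{\sqrt n}\log D_K+O_n(1).
\]
This proves the corollary. \qed

\subsection{Further remarks}

\begin{remark}[Limitations]
The order of $\Cl_K[\ell]$ corresponds to $M=\F_\ell[H]$. Then $\log m=n\log\ell$, and Theorem \ref{thm_class} is weaker than (\ref{trivial}). For fixed $\ell$ and large $n$, the theorem shows that $\ell$-torsion of size $D_K^c$, with $c>0$ fixed, cannot be concentrated in a few small isotypic pieces. It does not exclude torsion spread evenly over all of them.
\end{remark}

\begin{remark}[Numbers of generators]
Let $N$ be the product of the primes ramified in $K$. Corollary \ref{cor_gen} gives $O(\sqrt n\log N)+O_n(1)$ generators for $\Cl_K$. Harbater's conjecture \cite{Har94}, that tame Galois groups over $\Q$ have at most $\log N+O(1)$ generators, suggests that the factor $\sqrt n$ can be removed.
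\end{remark}

\section{Relation to counting number fields}\label{sec_count}

\subsection{Context of the discriminant multiplicity and Malle conjectures}
The generalized Malle conjecture of Ellenberg and Venkatesh \cite{EV05} predicts that there are $\ll X^{1+\ep}$ Galois $G$-extensions whose ramified primes have product at most $X$. Assumed for all $G$, it implies the discriminant multiplicity conjecture and Conjecture \ref{conj}; see \cite[\S5]{PTBW21}. Theorem \ref{thm_count} gives the exponent $\varpi+1$ in this problem.

For Galois fields ordered by discriminant, the conjectured exponent has order $1/n$. Ellenberg and Venkatesh \cite{EV06} obtained $3/8+\ep$ for $n\ge5$, and Lemke Oliver \cite{LO24} obtained $O(n^{-1/2})$. Like \cite{Alb20,LO24}, we argue by induction on normal subgroups. The new input is Theorem \ref{thm_main} at the abelian steps.

For the non-abelian steps we quote two results. First, there are $\ll_eX^{O((\log e)^2)}$ fields of degree $e\ge2$ and discriminant at most $X$ \cite{LOT22}. Second, every non-abelian finite simple group $T$ satisfies $|\Out T|\ll\log|T|$ and has a proper subgroup of index $\ll|T|^{3/7}$. These two estimates are read off from the tables in \cite[\S5.1]{KL90} and \cite[Table 4]{GMPS15}; the exponent $3/7$ is attained by the Ree groups ${}^2G_2(q)$.

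\subsection{Proof of Theorem \ref{thm_count}}
Let $S$ consist of $\infty$ and the primes dividing $nN$. We count surjections $G_S\to G$ by lifting along a chief series. Let $G_1$ be a quotient of $G$, of order $n_1$, and let $A$ be a minimal normal subgroup of $G_1$. Fix a surjection $G_S\to G_1/A$.

Suppose first that $A$ is abelian. It is then a simple $G_S$-module. The lifts to $G_1$, if there are any, are in bijection with the cocycles $G_S\to A$, so there are at most $|A|\,|H^1(G_S,A)|$ of them. Let $F$ be the fixed field of the stabilizer of a nonzero element of $A$. Its degree satisfies
\[
d\le\min(|A|,\,n_1/|A|)\le\sqrt{n_1}.
\]
We have $\ord_pD_F\le d$ for $p>d$ and $\ord_pD_F\ll_d1$ for $p\le d$. Also $|A|^{|S|}\ll_nN$. By Theorem \ref{thm_main}, the number of lifts is $\ll_nN^{a}$, where
\[
a=1+5(\log_2n_1)^2+n_1^{1/4}(\log n_1)^{1/2}\ll n_1^{1/4}(\log n_1)^{1/2}.
\]

Suppose next that $A\simeq T^j$ with $T$ non-abelian and simple. As $A$ has trivial center, a lift is determined by the resulting homomorphism $G_S\to\Aut A=\Aut T\wr S_j$. The group $\Aut T$ acts faithfully on its cosets modulo any proper subgroup of $T$. Hence $\Aut A$ embeds in a symmetric group $S_e$ with
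\[
e\ll j|T|^{3/7}\log|T|\le n_1^{3/7}\log n_1 .
\]
Up to conjugacy, a homomorphism $G_S\to S_e$ corresponds to a product of fields unramified outside $S$, of degrees $e_i$ with sum $e$. These fields have discriminants $\ll_nN^{e_i}$. So the number of lifts is $\ll_nN^{a}$ with $a\ll e(\log e)^2\ll n_1^{3/7}(\log n_1)^3$.

The order $n_1$ at least doubles at each step of the chief series. The sum of the exponents is therefore at most $\varpi$ if $C$ is large enough, which proves the first assertion. For the second, the product $N$ of the primes ramified in $K$ is at most $D_K^{2/n}$, and we sum over $N\le X^{2/n}$. \qed

\section{Known results toward Conjecture \ref{conj}, and relation to GRH}\label{sec_known}

We mention only pointwise results; see \cite[\S7]{PTBW21} for averages and moments.

\subsection{Unconditional results}
Conjecture \ref{conj} is known when the Galois group is an $\ell$-group, by work of Kl\"uners and Wang \cite{KW22} extending genus theory. For $\ell=2$ and every degree $n$, the exponent $1/2-1/(2n)+\ep$ is proved in \cite{BSTTTZ20}. For $3$-torsion in quadratic fields, Chan and Koymans \cite{CK25} lowered the exponent $1/3$ of \cite{EV07} to about $0.3193$. Wang \cite{Wan21} obtained power savings for non-cyclic elementary abelian groups.

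\subsection{Results using zero-free regions}
Under GRH, Ellenberg and Venkatesh \cite{EV07} proved the exponent $1/2-1/(2\ell(n-1))+\ep$. Frei, Sofos and Widmer \cite{FSW26} have recently shown that a quasi-Riemann hypothesis gives a bound of the same quality. These arguments use small split primes to show that $\Cl_K[\ell]$ has large index in $\Cl_K$, and so subtract a small amount from $1/2$. The proof of Theorem \ref{thm_main} counts the classes directly and needs no split primes. Its constants are ineffective as written, because Lemma \ref{lem_g} uses the Brauer--Siegel theorem.

\section{Appendix: exponents of monomials}\label{sec_app}

\begin{lemma}\label{lem_app}
Fix $d\ge1$ and $m\ge2$, and let $k\to\infty$. Let $\mathcal E\subset\{e\in\Z_{\ge0}^d:|e|\le k\}$ have $J=(1+o(1))k^d/(d!\,m)$ elements, and put $V=Jk/(d+1)$. The following estimates hold uniformly in $\mathcal E$.
\begin{enumerate}
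\item[(i)] We have $\sum_{e\in\mathcal E}|e|\ge(dm^{-1/d}-o(1))V$.
\item[(ii)] Uniformly for $a\in[0,1]^d$ with $\sum a_j=v/2>0$, we have
\[
\sum_{e\in\mathcal E}\langle a,e\rangle\ge\Big(\frac v2-\sqrt{v\log m}-o(1)\Big)V.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sum in (i) is smallest when $\mathcal E$ consists of $J$ vectors of least degree. These fill a simplex of side $(m^{-1/d}+o(1))k$, on which the mean degree is asymptotically $d/(d+1)$ times the side.

For (ii), let $\Omega$ be the union of the cubes $(e+[0,1)^d)/(k+d)$ with $e\in\mathcal E$. It occupies a proportion $1/m'$ of the standard simplex, where $m'=m+o(1)$. Let $Y_0,\dots,Y_d$ be independent exponential random variables of mean $1$, with sum $Y$. The point $\omega=(Y_1,\dots,Y_d)/Y$ is uniform on the simplex and independent of $Y$. Therefore
\[
I:=(d+1)\,\mathbb E\big[\langle a,\omega\rangle\mid\omega\in\Omega\big]=\mathbb E\Big[\sum_{j=1}^da_jY_j\ \Big|\ \omega\in\Omega\Big].
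\]
For $z>0$, Jensen's inequality gives
\[
e^{-zI}\le m'\,\mathbb E\,e^{-z\sum a_jY_j}=m'\prod_{j=1}^d(1+za_j)^{-1}\le m'\exp\Big(-\frac{zv}2+\frac{z^2v}4\Big).
\]
Here we used $\log(1+x)\ge x-x^2/2$ and $a_j^2\le a_j$. Take $z=2\sqrt{(\log m)/v}$, which is bounded below since $v\le2d$. This yields $I\ge v/2-\sqrt{v\log m}-o(1)$. Finally, the mean of $\langle a,e\rangle$ over $\mathcal E$ is at least $kI/(d+1)-d$.
\end{proof}

\end{document}
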